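\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Path-by-path uniqueness via pathwise mild solutions\\
for stochastic heat equations with distributional drift}
\author{Claude}
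\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the one-dimensional stochastic heat equation with additive space-time
white noise and a drift in the Besov space $\cC^\alpha$. Strong well-posedness is
known for $\alpha>-1$, and weak well-posedness for $\alpha>-3/2$. We close this gap.
For every $\alpha>-3/2$, on an interval and on the whole line, the equation has a
unique strong solution, and uniqueness even holds path by path. The drift may depend
measurably on time and space. In this generality the exponent $-3/2$ is optimal for
stability with respect to the drift. The proof applies the pathwise mild formulation
to the drift term.
\end{abstract}

\section{Introduction}

This paper is concerned with uniqueness for stochastic partial differential equations
(SPDEs) whose nonlinearity is a distribution. Such equations are usually treated by
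martingale estimates along adapted solutions. We fix the path of the noise instead,
and work with pathwise mild solutions in the spirit of \cite{PV,KNS}.
\medskip

More precisely, let $D$ be the real line, or the interval $[0,1]$ with periodic or
Neumann boundary conditions, and let $\xi$ be a space-time white noise. We study the
scalar equation
\begin{equation}\label{she}
\partial_tu=\tfrac12\partial_x^2u+b(t,x,u)+\xi,\qquad u(0,\cdot)=u_0,
\end{equation}
where $b(t,x,\cdot)$ lies in a bounded subset of $\cC^\alpha=B^\alpha_{\infty,\infty}(\R)$
with $\alpha<0$. The equation describes an elastic string in a singular potential.
The best known case is the skew stochastic heat equation, where $b$ is a multiple of
$\delta_0$, see \cite{BZ}.
\medskip

For bounded measurable $b$, strong well-posedness goes back to Gy\"ongy and Pardoux
\cite{GP}. Distributional drifts $b=b(u)$ were treated by Athreya, Butkovsky, L\^e and
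Mytnik \cite{ABLM} by means of the stochastic sewing lemma \cite{Le}. They proved
strong existence and pathwise uniqueness for $\alpha>-1$ and for some drifts at the
endpoint $\alpha=-1$, including finite measures, and they proved weak existence for
$\alpha>-3/2$. Butkovsky and Mytnik \cite{BM24} then obtained uniqueness in law for
$\alpha>-3/2$ on the interval. This leaves the question whether solutions are strong
and pathwise unique for $-3/2<\alpha\le-1$. The same two thresholds are recorded in the
introduction of the recent paper \cite{ABGS}. The answer is not a formality: for
stochastic differential equations with drift of negative regularity, pathwise uniqueness
can fail in the range where uniqueness in law holds \cite{HR}. Less is known about
path-by-path uniqueness in the sense of Davie \cite{Davie}, which also excludes
solutions that are not adapted. For \eqref{she} it was proved in \cite{BM19} for
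bounded measurable $b$, and we are not aware of such a result for distributions.
\medskip

One of our tools is the formula used by Kuehn, Neam\c{t}u and Sonner \cite{KNS},
following Pronk and Veraar \cite{PV}, to construct random attractors. In their setting
the stochastic convolution is not an It\^o integral, because the evolution family is
not adapted. An integration by parts leaves only increments of the integrator, and the
equation can then be studied for fixed $\omega$. In our problem the rough integrator is
$B_t=\int_0^tb(u_r)\dd r$, and the object that need not be adapted is the solution.
With $A=\frac12\partial_x^2$ and $P_t=e^{tA}$, the same integration by parts gives
\begin{equation}\label{intro:formula}
u_t=Z_t+P_tB_t-\int_0^tAP_{t-r}(B_t-B_r)\dd r,
\end{equation}
where $Z$ solves \eqref{she} with $b=0$. Each increment $B_t-B_r$ is tested here only
against a kernel of width $\sqrt{t-r}$. We show that, outside of a single null set,
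these quantities can be controlled for all candidate solutions at once.
\medskip

We prove that for every $\alpha>-3/2$ and almost every $\omega$ there is exactly one
solution of \eqref{intro:formula} in a natural regularity class
(Theorem~\ref{thm:main}). It is adapted and depends continuously on $b$. Strong
existence and pathwise uniqueness in the solution class of \cite{ABLM,BM24} follow
(Corollary~\ref{cor:strong}). On the whole line, even uniqueness in law appears to be
new for $\alpha<-1$. We also show that continuous dependence on $b$ fails from
$\alpha=-3/2$ on (Proposition~\ref{prop:sharp}).

No Gronwall estimate for the difference of two solutions is used. At a point where two
solutions touch they have the same tangent line, and \eqref{intro:formula} shows that
their drifts over a time $h$ then differ by $o(h)$. Hence every solution is enclosed
between two classical solutions with a smoothed drift, one pushed up and one pushed
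down by a deterministic force. By the Cameron--Martin formula these two have almost the
same expectation, so the enclosure collapses.
\medskip

Several ingredients have well-known origins. Uniform estimates of the drift averaged
along the noise are due to Davie \cite{Davie} and to Catellier and Gubinelli \cite{CG}.
Lemma~\ref{lem:local} is a form of the sewing lemma \cite{Gub} and of the reconstruction
theorem \cite{Hairer}, proved with a semigroup of test functions as in \cite{OW}.
Arguing at a touching point is the basic device of the theory of viscosity solutions
\cite{CIL}. Comparison and changes of measure were combined for \eqref{she} in
\cite{GP}, and small shifts of the noise underlie the coupling in \cite{BM24}. Finally,
order arguments are a classical way to pass from uniqueness in law to pathwise
uniqueness for one-dimensional stochastic differential equations. The new steps are the
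pathwise comparison for $\alpha>-3/2$ and the resulting enclosure.
\medskip

The paper is organized as follows. Section~\ref{sec:pre} fixes the setting and
introduces the two notions of solution. In Section~\ref{sec:main} we estimate the
averaged drift, derive an a priori bound and prove the main results.
Section~\ref{sec:ex} contains examples and the proof that the threshold is optimal.
\medskip

Some questions remain open. Our null set depends on $u_0$, so we do not obtain a
continuous random dynamical system. The comparison argument does not apply to systems.
The counterexample depends on time, and we make no claim that $-3/2$ is optimal for
drifts $b=b(u)$.

\section{Preliminaries}\label{sec:pre}

We work on the time interval $[0,1]$. Any finite horizon can be treated in the same way.
The norm of $L^m(\Omega)$ is denoted by $\|\cdot\|_{L^m}$.

\subsection{Heat kernels, noise and drifts}

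Let $g_t$ be the centered Gaussian density of variance $t$, let $P_tv=g_t*v$ and put
$\br x=1+|x|$. We use without further mention that $\br{x+y}\le\br x\br y$, that
$|\partial^kg_t|\le C_kt^{-k/2}g_{2t}$, and that $P_t\br\cdot^N$ is comparable to
$\br\cdot^N$ for bounded $t$ and fixed $N\in\R$.

Let $\Gamma$ be the trivial group if $D=\R$, the group of integer translations in the
periodic case, and the group generated by the reflections at $0$ and $1$ in the Neumann
case. Functions on $D$ are identified with $\Gamma$-invariant functions on $\R$. The heat
kernel of $D$ is $G_t(x,y)=\sum_{j\in\Gamma}g_t(x-jy)$, and
\begin{equation}\label{G}
ct^{-1/2}\le\int_DG_t(x,y)^2\dd y=G_{2t}(x,x)\le Ct^{-1/2},\qquad 0<t\le3 .
\end{equation}
Let $\xi$ be a white noise on $[0,1]\times D$, defined on a complete probability space,
with completed filtration $(\cF_t)$. We take a version of
\[
Z_t(x)=P_tu_0(x)+\int_0^t\!\int_DG_{t-r}(x,y)\,\xi(\mathrm{d}r,\mathrm{d}y)
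\]
that is continuous for $t>0$.

For $\gamma<0$ the space $\cC^\gamma$ consists of the tempered distributions $f$ on $\R$
with
\[
\|f\|_\gamma:=\sup_{0<\tau\le1}\tau^{-\gamma/2}\|P_\tau f\|_\infty<\infty .
\]
For $\theta\in[0,1]$ and $\tau\le 1$ one has the standard estimates
\begin{equation}\label{besov}
\|f'\|_{\gamma-1}\le C\|f\|_\gamma,\quad
\|f(\cdot+c)-f\|_{\gamma-\theta}\le C|c|^\theta\|f\|_\gamma,\quad
\|P_\tau f-f\|_{\gamma-\theta}\le C\tau^{\theta/2}\|f\|_\gamma .
\end{equation}

\begin{definition}
A \emph{drift of class} $\cC^\gamma$ is a deterministic family $b(t,x,\cdot)$,
$(t,x)\in[0,1]\times D$, such that $(t,x,a)\mapsto[P_\tau b(t,x,\cdot)](a)$ is measurable
for $\tau>0$ and $\|b\|_\gamma:=\sup_{t,x}\|b(t,x,\cdot)\|_\gamma<\infty$. It is
\emph{regular} if it is a bounded function whose derivatives in $a$ of all orders are
bounded. We write $f_n\to b$ in $\cC^{\gamma-}$ if $\sup_n\|f_n\|_\gamma<\infty$ and
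$\|f_n-b\|_{\gamma'}\to0$ for all $\gamma'<\gamma$.
\end{definition}

Primes on drifts denote derivatives in $a$, and we write $f(v_r)$ for the function
$x\mapsto f(r,x,v_r(x))$. The regular drifts $b_n(t,x,\cdot):=P_{4^{-n}}b(t,x,\cdot)$,
$n\ge0$, converge to $b$ in $\cC^{\gamma-}$.

\subsection{A supremum estimate for random fields}

We need the following weighted form of Kolmogorov's criterion.

\begin{lemma}\label{lem:kolm}
Let $X$ be a continuous random field on $\{0\le s<t\le1\}\times\R^k$ and let $\lambda>0$.
Write $h=t-s$ and $\delta=|s-s'|+|t-t'|+|\zeta-\zeta'|$. Suppose that for all $m\ge2$
\[
\|X(s,t,\zeta)\|_{L^m}\le C_mh^\lambda,\qquad
\|X(s,t,\zeta)-X(s',t',\zeta')\|_{L^m}\le C_m\br\zeta h^{-1}\delta^{1/4}
\quad\text{if }\delta\le h/4 .
\]
Then, for every $\varepsilon>0$, the moments of
$\sup h^{\varepsilon-\lambda}\br\zeta^{-\varepsilon}|X(s,t,\zeta)|$ are finite, with
bounds depending only on $k,\lambda,\varepsilon$ and the constants $C_m$.
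\end{lemma}

\begin{proof}
Restrict $X$ to the convex set where $2^{-j-1}\le h\le2^{-j}$ and $\zeta$ lies in the
unit cube centered at $i\in\mathbb Z^k$. On this set the second bound holds for all
$\delta$, because of the first one. A geometric mean of the two bounds estimates the
increments by $C2^{-j(\lambda-\varepsilon/2)}\br i^{\varepsilon/2}\delta^\theta$ for some
$\theta>0$ independent of $m$. For large $m$, Kolmogorov's criterion bounds the $L^m$-norm
of the supremum over this set by $C2^{-j(\lambda-\varepsilon/2)}\br i^{\varepsilon/2}$.
Now divide by the weight and sum the $m$-th powers over $j$ and $i$.
\end{proof}

\subsection{Pathwise mild solutions for distributional drifts}

The following hypotheses are in force until the end of Section~\ref{sec:main}.
\medskip

\noindent\textbf{Assumptions}
\begin{itemize}
\item[(Data)] The initial datum $u_0$ is deterministic, bounded and measurable.
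\item[(Drift)] The drift $b$ is of class $\cC^\alpha$ with $-3/2<\alpha<0$.
\item[(Class)] The exponent $\kappa$ satisfies $\max\{\frac12,\frac{1-\alpha}4\}<\kappa<\frac58$.
\end{itemize}
Such a $\kappa$ exists precisely because $\alpha>-3/2$. We fix $\beta\in(1-4\kappa,\alpha)$
and put
\[
\sigma=\frac12\Big(\kappa+\frac{\beta-1}4\Big)\in\Big(0,\frac3{16}\Big),\qquad\eta=\frac\sigma2 .
\]
Note that $\beta>-3/2$. Unless stated otherwise, the constants $c,C>0$ depend only on
$D$, on these exponents and on the order of the moment under consideration.

Let $\cV$ be the space of continuous, $\Gamma$-invariant functions $\psi$ on
$[0,1]\times\R$ with $\psi_0=0$ and $\sup_{t,y}|\psi_t(y)|/\br y<\infty$, for which
\[
[\psi]_x:=\sup_{0\le s<t\le1}\ \sup_{y\in\R}
\frac{|\psi_t(y)-P_{t-s}\psi_s(y)|}{(t-s)^\kappa\br{y-x}}
\]
is finite for some, hence for every, $x\in\R$. We have $[\psi]_y\le\br{y-x}[\psi]_x$ and
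$|\psi_t(x)|\le[\psi]_xt^\kappa$.

For a regular drift $f$ and a measurable function $v$ on $[0,1]\times\R$ we set
\[
T^f_{s,t}[v]=P_{(t-s)/2}\int_s^tf(Z_r+v_r)\dd r,\qquad
M^f_{s,t}[v]=\int_s^tP_{t-r}f(Z_r+v_r)\dd r .
\]
Thus $T^f$ is a smoothed increment of the integrated drift, and $M^f$ is the Duhamel
integral. Since $\int_s^{r'}AP_{t-r}\dd r=P_{t-s}-P_{t-r'}$, Fubini's theorem gives the
pathwise mild formula
\begin{equation}\label{pms}
M^f_{s,t}[v]=P_{(t-s)/2}T^f_{s,t}[v]-\int_s^tAP_{(t-r)/2}T^f_{r,t}[v]\dd r .
\end{equation}

\begin{definition}\label{def:pms}
Fix $\omega$. A function $u=Z(\omega)+\psi$ is a \emph{pathwise mild solution} of
\eqref{she} if $\psi\in\cV$, the pointwise limits
$T^b_{s,t}[\psi]=\lim_nT^{b_n}_{s,t}[\psi]$ exist for all $s<t$, and
\[
\psi_t=P_{t/2}T^b_{0,t}[\psi]-\int_0^tAP_{(t-r)/2}T^b_{r,t}[\psi]\dd r,\qquad0<t\le1,
\]
with absolutely convergent integrals.
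\end{definition}

This is the precise meaning of \eqref{intro:formula}. No measurability in $\omega$ is
required. We also recall the probabilistic notion of \cite{ABLM,BM24}.

\begin{definition}\label{def:reg}
Let $\xi$ be a white noise with respect to some filtration. An adapted random field
$u=Z+\psi$, with $\psi$ continuous and $\psi_0=0$, is a \emph{regularized solution} if
$M^{f_n}_{0,t}[\psi](x)\to\psi_t(x)$ locally uniformly in probability for all regular
drifts $f_n\to b$ in $\cC^{\alpha-}$. It is \emph{of class} $5/8$ if
\begin{equation}\label{class}
\sup_{s<t}\sup_x\,(t-s)^{-5/8}\|\psi_t(x)-P_{t-s}\psi_s(x)\|_{L^m}<\infty
\qquad\text{for all }m\ge2 .
\end{equation}
\end{definition}

\begin{remark}
The solutions considered in \cite{ABLM,BM24} satisfy \eqref{class}, since the natural
exponent there is $1+\alpha/4>5/8$. We do not use any result from these papers.
\end{remark}

Elements of $\cV$ are well approximated by their tangent lines. For an affine function
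$p$ on $\R$ and $h>0$ we write $|p|_{y,h}=|p(y)|+\sqrt h\,|p'|$.

\begin{lemma}\label{lem:taylor}
Let $\psi\in\cV$ and $[\psi]_x\le R$. Then $\psi_t\in C^1(\R)$, and the tangent lines
$\pi_{t,y}=\psi_t(y)+\partial\psi_t(y)(\cdot-y)$ satisfy, for $|t-s|\le h\le1$,
\[
|\pi_{s,y}|_{y,1}\le CR\br{y-x},\qquad
|\pi_{s,y}-\pi_{t,x}|_{y,h}\le CR\br{y-x}\big(h+|y-x|^2\big)^\kappa .
\]
\end{lemma}

\begin{proof}
Extend $\psi$ by zero to negative times, which does not change $[\psi]_x$. Put
$\phi^\tau_t=P_\tau\psi_{t-\tau}$, so that $\phi^\tau_t=0$ for $\tau\ge1$. For $\tau\le2$,
the $k$-th derivative of
$\phi_t^{\tau/2}-\phi_t^\tau=P_{\tau/2}(\psi_{t-\tau/2}-P_{\tau/2}\psi_{t-\tau})$ at $y$ is
bounded by $CR\br{y-x}\tau^{\kappa-k/2}$. We sum over the scales $2^{-j}\tau$ for
$k=0,1$, and over the scales $2^j\tau$ for $k=2$. Since $\frac12<\kappa<1$, this gives
\begin{align*}
|\partial^k(\psi_t-\phi_t^\tau)(y)|&\le CR\br{y-x}\tau^{\kappa-k/2}\qquad(k=0,1),\\
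|\partial^2\phi^\tau_t(y)|&\le CR\br{y-x}\tau^{\kappa-1}.
\end{align*}
The choice $\tau=1$ yields the first claim. The choice $\tau=\min\{|y-x|^2,1\}$ yields
$|\partial\psi_t(y)-\partial\psi_t(x)|\le CR\br{y-x}|y-x|^{2\kappa-1}$, and hence the
second claim for $s=t$.

If $\tau=t-s>0$, then $\phi^{2\tau}_t=P_\tau\phi^\tau_s$. The bound for
$\partial^2\phi_s^\tau$ shows that
$|\partial^k(P_\tau\phi_s^\tau-\phi_s^\tau)(y)|\le CR\br{y-x}\tau^{\kappa-k/2}$ for
$k=0,1$. Therefore $\partial^k(\psi_t-\psi_s)(y)$ obeys the same bound, and the general
case follows.
\end{proof}

\section{Path-by-path well-posedness for singular stochastic heat equations}\label{sec:main}

\subsection{Averaged drift and a priori bound}

We begin with a moment estimate. It uses the decorrelation of the noise in space as well
as in time, and this is why it reaches down to regularity $-3$.

\begin{lemma}\label{lem:moment}
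Let $\gamma\in(-3,0)$, $0\le s<t\le1$, $\ell\in[t-s,2]$ and $x\in\R$. Let $F(r,y,a)$ be
deterministic, measurable and smooth in $a$, with
$\int_\R\sup_{r,a}(|F|+|F'|+|F''|)\dd y<\infty$ and
$\|F(r,y,\cdot)\|_\gamma\le g_\ell(y-x)$. Then, for $m\ge2$,
\[
\Big\|\int_s^t\!\int_\R F(r,y,Z_r(y))\dd y\dd r\Big\|_{L^m}\le C_{m,\gamma}(t-s)^{1+\gamma/4}.
\]
\end{lemma}

\begin{proof}
Fix $(r,y)$ and write $F=F(r,y,\cdot)$. For $\rho\in[s,r]$ let
$N_\rho=\E[Z_r(y)\,|\,\cF_\rho]$. The conditional variance of $Z_r(y)$ is
$V_\rho=\int_0^{r-\rho}G_{2\tau}(y,y)\dd\tau$, which is comparable to $\sqrt{r-\rho}$ by
\eqref{G}. It\^o's formula gives
\[
F(Z_r(y))=(P_{V_s}F)(N_s)+\int_s^r\!\int_D(P_{V_\rho}F')(N_\rho)\,G_{r-\rho}(y,z)\,
\xi(\mathrm{d}\rho,\mathrm{d}z).
\]
We integrate over $(r,y)$ and put $h=t-s$. The first term is bounded by
$C(r-s)^{\gamma/4}g_\ell(y-x)$ and contributes at most $Ch^{1+\gamma/4}$. By the
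stochastic Fubini theorem, the second term gives a stochastic integral over
$[s,t]\times D$ whose integrand at $(\rho,z)$ is bounded by
\[
C\int_\rho^t(r-\rho)^{(\gamma-1)/4}\,G_{\ell+r-\rho}(x,z)\dd r .
\]
Since $\gamma>-3$, the norm of this function in $L^2(D)$ is at most
$Ch^{(3+\gamma)/4}\ell^{-1/4}\le Ch^{(2+\gamma)/4}$. So the quadratic variation is at most
$Ch^{2+\gamma/2}$, and the Burkholder--Davis--Gundy inequality completes the proof.
\end{proof}

For a regular drift $f$ and $x\in\R$, let $\Lambda_x(f)$ be the smallest constant
$\Lambda\in[0,\infty]$ such that
\begin{align}
|T^f_{s,t}[p](y)|&\le\Lambda\,(K\br{y-x})^\eta\,h^{5/8},\label{L1}\\
|T^f_{s,t}[p](y)-T^f_{s,t}[q](y)|&\le\Lambda\,(K\br{y-x})^\eta\,h^{1+\sigma-\kappa}|p-q|_{y,h}\label{L2}
\end{align}
for all $s<t$ with $h=t-s$, all $y\in\R$, all $K\ge1$ and all affine $p,q$ with
$|p|_{y,1},|q|_{y,1}\le K$. It is a seminorm in $f$, and
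$\Lambda_y(f)\le\br{y-x}^\eta\Lambda_x(f)$.

\begin{lemma}\label{lem:Lambda}
For all $m\ge2$ and $x\in\R$ we have $\|\Lambda_x(f)\|_{L^m}\le C\|f\|_\beta$.
\end{lemma}

\begin{proof}
Assume $\|f\|_\beta=1$. For $\zeta=(y-x,c_0,c_1)\in\R^3$ let $p=c_0+c_1(\cdot-y)$ and
consider the continuous fields
\[
X_j(s,t,\zeta)=\int_s^t\!\int_\R k_j(z-y)\,f_j\big(r,z,Z_r(z)+p(z)\big)\dd z\dd r,
\qquad j=0,1,2,
\]
where $f_0=f$, $f_1=f_2=f'$, $k_0=k_1=g_{h/2}$ and $k_2(z)=h^{-1/2}z\,g_{h/2}(z)$. Then
$X_0=T^f_{s,t}[p](y)$, $\partial_{c_0}X_0=X_1$ and $\partial_{c_1}X_0=\sqrt h\,X_2$.
Since $|k_j|\le Cg_h$, Lemma~\ref{lem:moment} gives
\[
\|X_0\|_{L^m}\le Ch^{1+\beta/4},\qquad
\|X_1\|_{L^m}+\|X_2\|_{L^m}\le Ch^{1+(\beta-1)/4}=Ch^{1+2\sigma-\kappa}.
\]
Now change $(s,t,\zeta)$ by $\delta\le h/4$. This has three effects. First, the time
interval changes by two intervals of length at most $\delta$, which contribute at most
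$C\delta^{1/4}$ by Lemma~\ref{lem:moment}. Second, the kernel $k_j(z-y)$ changes by at
most $C\delta h^{-1}g_{2h}(z-y)$. Third, $p(z)$ changes by at most
$C\delta\br\zeta\br{z-y}$. By \eqref{besov}, the last two changes alter the integrand by a
function whose norm in $\cC^{\beta-5/4}$ is at most
$C\br\zeta h^{-1}\delta^{1/4}g_{2h}(z-y)$. Since $\beta-5/4>-3$, Lemma~\ref{lem:moment}
applies once more, and the hypotheses of Lemma~\ref{lem:kolm} are satisfied.

We apply that lemma with $\varepsilon=\min\{\eta,\beta/4+3/8\}$. The bound for $X_0$ gives
\eqref{L1}. The bounds for $X_1$, $X_2$ and the mean value theorem give \eqref{L2}.
\end{proof}

The next lemma is deterministic. It passes from affine functions to arbitrary elements of
$\cV$ and, by means of \eqref{pms}, from increments to Duhamel integrals.

\begin{lemma}\label{lem:local}
Let $f$ be regular, $\Lambda=\Lambda_x(f)$, $R\ge1$ and $h=t-s>0$. Let $p,q$ be affine
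with $|p|_{x,1},|q|_{x,1}\le R$, and let $\psi\in\cV$ with $[\psi]_x\le R$ and tangent
lines $\pi$. Then
\begin{align}
|M^f_{s,t}[p](x)-M^f_{s,t}[q](x)|&\le C\Lambda R^\eta h^{1+\sigma-\kappa}|p-q|_{x,h},\label{M1}\\
|M^f_{s,t}[\psi](x)-M^f_{s,t}[\pi_{t,x}](x)|&\le C\Lambda R^{1+\eta}h^{1+\sigma},\label{M2}\\
|M^f_{s,t}[\psi](x)|+|T^f_{s,t}[\psi](x)|&\le C\Lambda R^\eta\big(h^{5/8}+Rh^{1+\sigma}\big).\label{M3}
\end{align}
\end{lemma}

\begin{proof}
We drop the superscript $f$. By \eqref{pms},
\begin{equation}\label{transfer}
|M_{s,t}[v]|\le P_{h/2}|T_{s,t}[v]|+C\int_0^hP_\tau|T_{t-\tau,t}[v]|\,\frac{\mathrm{d}\tau}\tau,
\end{equation}
and the same holds for differences $M[v]-M[\tilde v]$. We have
$|p|_{y,1}\le R\br{y-x}$ and $|p-q|_{y,\tau}\le(1+|y-x|/\sqrt h)\,|p-q|_{x,h}$ for
$\tau\le h$. Hence \eqref{L2} and \eqref{transfer} give \eqref{M1}. In the same way,
\eqref{L1} gives
\begin{equation}\label{M0}
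|M_{s,t}[p](x)|\le C\Lambda R^\eta h^{5/8}.
\end{equation}

Next we use Lemma~\ref{lem:taylor} with base point $y$, where $[\psi]_y\le R\br{y-x}$. If
$\tau=r'-r>0$ and $|t-r'|\le\tau$, that lemma and \eqref{L2} yield
\begin{equation}\label{germ}
\big|T_{r,r'}[\pi_{r',z}](z)-T_{r,r'}[\pi_{t,y}](z)\big|
\le C\Lambda R^{1+\eta}\br{y-x}^2\br{z-y}^2\,\tau^{1+\sigma}\Big(1+\frac{|z-y|^2}\tau\Big).
\end{equation}
Consider the remainder
\[
\cR_{s,t}(y)=T_{s,t}[\psi](y)-T_{s,t}[\pi_{t,y}](y).
\]
With $\bar t=(s+t)/2$ we have $T_{s,t}[v]=P_{h/4}(T_{s,\bar t}[v]+T_{\bar t,t}[v])$ for
every $v$. We apply this to $v=\psi$ and to $v=\pi_{t,y}$, and obtain from \eqref{germ}
\[
\big|\cR_{s,t}(y)-P_{h/4}(\cR_{s,\bar t}+\cR_{\bar t,t})(y)\big|
\le C\Lambda R^{1+\eta}\br{y-x}^2h^{1+\sigma}.
\]
Iterate this $n$ times. The heat kernels that accumulate have total variance at most
$h/2$, so
\[
|\cR_{s,t}(y)|\le C\Lambda R^{1+\eta}\br{y-x}^2\sum_{j<n}2^j(2^{-j}h)^{1+\sigma}
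+\sum_IP_{(1-2^{-n})h/2}|\cR_I|(y),
\]
where $I$ runs over the $2^n$ dyadic subintervals of $[s,t]$. Since $f'$ is bounded,
Lemma~\ref{lem:taylor} gives $|\cR_I(y)|\le C\|f'\|_\infty R\br{y-x}|I|^{1+\kappa}$. Thus
the last sum tends to zero, and
\begin{equation}\label{rem}
|\cR_{s,t}(y)|\le C\Lambda R^{1+\eta}\br{y-x}^2h^{1+\sigma}.
\end{equation}
From \eqref{rem} and \eqref{germ} we get
\[
P_{\tau'}\big|T_{t-\tau,t}[\psi]-T_{t-\tau,t}[\pi_{t,x}]\big|(x)
\le C\Lambda R^{1+\eta}\tau^{1+\sigma}\qquad\text{for }\tau'\le\tau\le h,
\]
and \eqref{M2} follows from \eqref{transfer}. Finally, \eqref{M3} follows from
\eqref{M2} and \eqref{M0} for $M$, and from \eqref{rem} and \eqref{L1} for $T$.
\end{proof}

We now pass to the distribution $b$. By \eqref{besov}, the norms
$\|b_{n+1}-b_n\|_\beta$ decay geometrically. So by Lemma~\ref{lem:Lambda} the moments of
\[
\Lambda^*_x:=\Lambda_x(b_0)+\sum_{n\ge0}\Lambda_x(b_{n+1}-b_n)
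\]
are bounded uniformly in $x$, with bounds depending on $\|b\|_\alpha$. Let
$\Omega_1=\{\Lambda_0^*<\infty\}$, a set of full measure.

The maps $T^f$ and $M^f$ are linear in $f$. Hence, on $\Omega_1$, the functions
$T^{b_n}_{s,t}[v]$ and $M^{b_n}_{s,t}[v]$ converge for \emph{every} $v$ that is affine or
belongs to $\cV$. We call the limits $T^b$ and $M^b$. By \eqref{M3}, applied with base
point $y$, the convergence for $v\in\cV$ is uniform after division by
$\br y^2(t-s)^{5/8}$. Consequently, \eqref{pms} and the identity
$M_{r,t}=P_{t-s}M_{r,s}+M_{s,t}$ for $r<s<t$ pass to the limit. Defining $\Lambda_x(b)$ by
\eqref{L1} and \eqref{L2}, we have
\[
\Lambda_x(b)\le\Lambda_x^*,\qquad\Lambda_x(b_n)\le\Lambda_x^*,\qquad
\Lambda_x(b-b_n)\to0\ \text{ locally uniformly in }x .
\]
In this way Lemmas~\ref{lem:Lambda} and~\ref{lem:local} extend to all drifts of class
$\cC^\alpha$.

Let $\vartheta$ be a bounded, continuous, $\Gamma$-invariant function on $\R$. We say that
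$\psi\in\cV$ \emph{solves} $\mathrm{Eq}(f,\vartheta)$ if
\[
\psi_t=M^f_{0,t}[\psi]+\int_0^tP_r\vartheta\dd r,\qquad0<t\le1 .
\]
On $\Omega_1$, the function $Z+\psi$ is a pathwise mild solution of \eqref{she} if and
only if $\psi$ solves $\mathrm{Eq}(b,0)$. If $f$ is regular, then
$\mathrm{Eq}(f,\vartheta)$ has a unique solution by Picard iteration, and this solution is
adapted. It is nondecreasing in $\vartheta$, because the difference of two such solutions
satisfies a linear heat equation with a bounded potential.

\begin{lemma}\label{lem:apriori}
Every solution $\psi$ of $\mathrm{Eq}(f,\vartheta)$ satisfies, for all $x\in\R$,
\[
[\psi]_x\le C\big(1+\Lambda_x(f)^{1/\eta}+\|\vartheta\|_\infty\big).
\]
\end{lemma}

\begin{proof}
Put $\Lambda=\Lambda_x(f)$, $R=1+[\psi]_x$ and $R_y=R\br{y-x}$. By \eqref{M3},
\begin{equation}\label{My}
|M^f_{s,t}[\psi](y)|\le C\Lambda\br{y-x}^\eta R_y^\eta\big(h^{5/8}+R_yh^{1+\sigma}\big).
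\end{equation}
Fix $y$. If $h\le1/R_y$, the last factor is at most $2R_y^{1-\sigma}h^\kappa$. If
$h>1/R_y$, we split $[s,t]$ into at most $2hR_y$ intervals $[t_i,t_{i+1}]$ of length at
most $1/R_y$ and write $M_{s,t}=\sum_iP_{t-t_{i+1}}M_{t_i,t_{i+1}}$. By \eqref{My}, each
summand is bounded at $y$ by $C\Lambda\br{y-x}^\eta R_y^{\eta-\sigma}$. Since
$\sigma=2\eta$, we find in both cases
\[
|M^f_{s,t}[\psi](y)|\le C\Lambda R^{1-\eta}\br{y-x}\,h^\kappa .
\]
Now $\psi_t-P_h\psi_s=M^f_{s,t}[\psi]+\int_0^hP_r\vartheta\dd r$, and therefore
$R\le1+C\Lambda R^{1-\eta}+\|\vartheta\|_\infty$. As $R$ is finite, Young's inequality
proves the claim.
\end{proof}

\subsection{Existence and uniqueness of solutions}

The following lemma takes the place of a stability estimate. It bounds the force that can
act at a point where two solutions touch.

\begin{lemma}\label{lem:touch}
Let $\omega\in\Omega_1$, let $\psi$ solve $\mathrm{Eq}(b,0)$ and let $\phi$ solve
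$\mathrm{Eq}(b_n,\vartheta)$. Let $\chi\in C^2(\R)$ be positive and of linear growth.
Suppose that $\psi-\phi\le\chi$ on $[0,t]\times\R$, with equality at $(t,x)$. If
$R\ge\max\{1,[\psi]_x,[\phi]_x\}$ and $0<h\le t$, then
\begin{align*}
\frac1h\int_0^hP_r\vartheta(x)\dd r\le\ &\frac{P_h\chi(x)-\chi(x)}h
+C\Lambda_x^*R^\eta\Big(Rh^\sigma+h^{\sigma-\kappa}\big(\chi(x)+|\chi'(x)|\big)\Big)\\
&+C\Lambda_x(b-b_n)R^{1+\eta}h^{-3/8}.
\end{align*}
\end{lemma}

\begin{proof}
Let $w=\psi-\phi$ and $s=t-h$. Since $w_s\le\chi$, the two equations give
\begin{align*}
\chi(x)-P_h\chi(x)&\le w_t(x)-P_hw_s(x)\\
&=\big(M^b_{s,t}[\psi]-M^b_{s,t}[\phi]\big)(x)+M^{b-b_n}_{s,t}[\phi](x)-\int_0^hP_r\vartheta(x)\dd r .
\end{align*}
Let $p$ and $q$ be the tangent lines of $\psi_t$ and $\phi_t$ at $x$. The $C^1$-function
$w_t-\chi$ attains its maximum $0$ at $x$, so that
$|p-q|_{x,h}\le\chi(x)+|\chi'(x)|$. We replace $\psi$ by $p$ and $\phi$ by $q$ using
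\eqref{M2}, and we estimate $M^b[p]-M^b[q]$ by \eqref{M1}. The term with $b-b_n$ is
estimated by \eqref{M3}.
\end{proof}

Given $\vartheta\ge0$, we denote by $\phi_n^\pm$ the solution of
$\mathrm{Eq}(b_n,\pm\vartheta)$, and by $\psi^n$ the solution of $\mathrm{Eq}(b_n,0)$.
Then $\phi_n^-\le\psi^n\le\phi_n^+$. We show that these classical solutions also enclose
every solution of the singular equation. On the interval a small constant force is
enough. On the line we use a force that is large, but concentrated far away.

\begin{lemma}\label{lem:enclose}
In each of the two situations below there is $n_0$, depending on $\omega$ and on the
parameters, such that
\begin{equation}\label{enclose}
\phi_n^--\chi\le\psi\le\phi_n^++\chi\qquad\text{on }[0,1]\times\R
\end{equation}
for all $n\ge n_0$ and all solutions $\psi$ of $\mathrm{Eq}(b,0)$.
\begin{itemize}
\item[(i)] $D=[0,1]$, $\omega\in\Omega_1$, $\vartheta\equiv\varepsilon\in(0,1]$, and $\chi$
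is any positive constant.
\item[(ii)] $D=\R$, $K,L\ge1$, $\omega\in\Omega_1$ satisfies
$\max\{\Lambda^*_L,\Lambda^*_{-L}\}\le K$, and
\[
\vartheta(x)=\Theta\big(\br{x-L}^{-1}+\br{x+L}^{-1}\big),\qquad\chi=\chi_{K,L}.
\]
Here $\Theta$ is a suitable constant depending on $K$ but not on $L$, and $\chi_{K,L}$ is
a suitable deterministic function that tends to zero pointwise as $L\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
We prove the upper bound. The lower one follows by reversing all signs. Let
$w=\psi-\phi_n^+$.

(i) By Lemma~\ref{lem:apriori} there is $R=R(\omega)\ge1$ that bounds $\Lambda_x^*$,
$[\psi]_x$ and $[\phi_n^+]_x$ for all $x\in[0,1]$, all $n$ and all $\psi$. It suffices to
consider $\chi\equiv3Rh^\kappa$ with $h$ small. If $w<\chi$ fails, there is a first time
$t$ at which $w_t(x)=\chi$ for some $x$, and by $\Gamma$-invariance we may take
$x\in[0,1]$. Since $w_t(x)\le2Rt^\kappa$, we have $t\ge h$. Lemma~\ref{lem:touch} gives
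\[
\varepsilon\le CR^{2+\eta}h^\sigma+C\Lambda_x(b-b_n)R^{1+\eta}h^{-3/8}.
\]
This is false if we first choose $h$ small and then $n$ large.

(ii) Let $\varrho(x)=\br{|x|-L}$. By Lemma~\ref{lem:apriori} there is $R_0=R_0(K)\ge1$ such
that, for $\Theta\ge R_0$ and all $x$,
\[
\Lambda^*_x\le K\varrho(x)^\eta,\qquad[\psi]_x,\ [\psi^n]_x\le R_0\varrho(x),\qquad
[\phi_n^+]_x\le C\Theta\varrho(x).
\]
Because $\phi_n^+\ge\psi^n$, we have a bound that does not involve $\Theta$, namely
\begin{equation}\label{wbound}
w_t(x)\le2R_0\varrho(x)\,t^\kappa .
\end{equation}
Put $\nu=3\kappa/\sigma-1$. Fix a smooth positive function $\mu$ with $\mu(y)=1+y$ for
$y\ge0$ and $\mu(y)=|y|^{-\nu}$ for $y\le-2$, and define
\[
\chi(x)=3R_0\big(\mu(x-L)+\mu(-x-L)\big).
\]
This function tends to zero pointwise as $L\to\infty$. It satisfies
$|\chi''|\le CR_0/\varrho$ on $\R$ and $\chi\ge3R_0\varrho$ for $|x|\ge L$. For $|x|\le L$
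we have $\chi\ge cR_0\varrho^{-\nu}$ and $\chi+|\chi'|\le CR_0\varrho^{-\nu}$.

By \eqref{wbound}, $w<\chi$ for $|x|\ge L$. So if $w<\chi$ fails somewhere, there is a
first touching point $(t,x)$, and $|x|<L$. Write $\varrho=\varrho(x)$. Comparing
\eqref{wbound} with the lower bound for $\chi$, we get
$t\ge c\varrho^{-(\nu+1)/\kappa}=c\varrho^{-3/\sigma}$. For large $\Theta$ we may therefore
apply Lemma~\ref{lem:touch} with
\[
h=\Theta^{-1}\varrho^{-3/\sigma},\qquad R=C\Theta\varrho .
\]
The left-hand side there is at least $c\Theta/\varrho$, and the first term on the right is
at most $CR_0/\varrho$. Moreover,
\[
Rh^\sigma=C\Theta^{1-\sigma}\varrho^{-2},\qquad
h^{\sigma-\kappa}\varrho^{-\nu}=\Theta^{\kappa-\sigma}\varrho^{-2},
\]
so the second term is at most $CKR_0\Theta^{1-\eta}/\varrho$. Multiplying by $\varrho$,
which is at most $1+L$, we arrive at
\[
c\,\Theta\le CKR_0\,\Theta^{1-\eta}+C_{\Theta,L}\sup_{|x|\le L}\Lambda_x(b-b_n).
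\]
Choose $\Theta=\Theta(K)$ so large that the first term on the right is at most
$c\Theta/2$. Then the inequality is false for large $n$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $D$ be the real line, or the unit interval with periodic or Neumann boundary
conditions. Let $u_0$ be bounded and measurable, and let $b$ be a drift of class
$\cC^\alpha$ with $\alpha\in(-3/2,0)$. There is a set $\Omega_0$ of full measure such that,
for every $\omega\in\Omega_0$, equation \eqref{she} has exactly one pathwise mild solution
$u$. Moreover:
\begin{itemize}
\item[(a)] The classical solutions with drifts $b_n$ converge to $u$ locally uniformly on
$\Omega_0$. In particular, $u$ is adapted to $(\cF_t)$.
\item[(b)] If $f_n\to b$ in $\cC^{\alpha-}$, the solutions with drifts $f_n$ converge to
$u$ locally uniformly in probability.
\end{itemize}
\end{theorem}

\begin{proof}
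\emph{Uniqueness.} Fix $(t,x)$. For $\omega\in\Omega_1$ let $S(\omega)$ be the diameter of
the set of values $\psi_t(x)$, where $\psi$ runs over all solutions of $\mathrm{Eq}(b,0)$.
We show that $S=0$ almost surely. As we do not know in advance that $S$ is measurable, we
use the outer measure $\PP^*$.

By Lemma~\ref{lem:apriori}, the random variables $u^n_t(x)=Z_t(x)+\psi_t^n(x)$ are bounded
in $L^2(\Omega)$. We pass to a subsequence along which they converge weakly to an
$\cF_1$-measurable $U$. For $k\in L^2([0,1]\times D)$ let
\[
\cE(k)=\exp\Big(\int k\,\mathrm{d}\xi-\tfrac12\|k\|_{L^2}^2\Big).
\]
The function $Z+\phi_n^\pm$ is the classical solution with drift $b_n$ and noise
$\xi\pm\vartheta$. Hence the Cameron--Martin formula gives
\[
\E\big[(\phi_n^+-\phi_n^-)_t(x)\big]=\E\big[u_t^n(x)\big(\cE(\vartheta)-\cE(-\vartheta)\big)\big].
\]
Since $\phi_n^+\ge\phi_n^-$, Fatou's lemma shows that
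$Y_\vartheta:=\liminf_n(\phi_n^+-\phi_n^-)_t(x)\ge0$ satisfies
\begin{equation}\label{CM}
\E Y_\vartheta\le\E\big[U\big(\cE(\vartheta)-\cE(-\vartheta)\big)\big].
\end{equation}

Let $D=[0,1]$ and $\vartheta\equiv\varepsilon$. By Lemma~\ref{lem:enclose}(i),
$S\le Y_\vartheta$ on $\Omega_1$. The right-hand side of \eqref{CM} tends to zero as
$\varepsilon\to0$, so $S=0$ almost surely.

Let $D=\R$, fix $K$ and take $\vartheta$ as in Lemma~\ref{lem:enclose}(ii). Then
$S\le Y_\vartheta+2\chi_{K,L}(x)$ outside of an event of probability at most $C/K$, where
$C$ depends on $b$ but not on $L$. As $L\to\infty$, the functions $\vartheta$ stay bounded
in $L^2([0,1]\times\R)$ and tend to zero weakly. Therefore $\cE(\pm\vartheta)$ stays
bounded in $L^2(\Omega)$, and
\[
\E[\cE(\pm\vartheta)\cE(k)]=e^{\pm(\vartheta,k)_{L^2}}\longrightarrow1=\E\,\cE(k)
\qquad\text{for every }k .
\]
The variables $\cE(k)$ span a dense subspace of $L^2(\Omega,\cF_1)$, so
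$\cE(\pm\vartheta)\to1$ weakly. By \eqref{CM}, $\E Y_\vartheta\to0$. We conclude that
$\PP^*(S>\delta)\le C/K$ for all $\delta>0$ and all $K$. Again $S=0$ almost surely.

Let $\Omega_0\subset\Omega_1$ be a set of full measure on which $S=0$ for all rational
$(t,x)$. By continuity, there is at most one solution for each $\omega\in\Omega_0$.

\emph{Existence and convergence.} Fix $\omega\in\Omega_0$. Suppose that $\tilde\psi^n$
solves $\mathrm{Eq}(f_n,0)$ and that $\Lambda_0(f_n-b)\to0$. By Lemma~\ref{lem:apriori},
the norms $[\tilde\psi^n]_0$ are bounded. By Lemma~\ref{lem:taylor} and the
Arzel\`a--Ascoli theorem, every subsequence has a further subsequence that converges
locally uniformly to some $\psi\in\cV$. For fixed $k$, dominated convergence gives
$M^{b_k}_{0,t}[\tilde\psi^n](x)\to M^{b_k}_{0,t}[\psi](x)$ along it. By \eqref{M3},
\[
\big|M^{f_n-b_k}_{0,t}[\tilde\psi^n](x)\big|+\big|M^{b-b_k}_{0,t}[\psi](x)\big|
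\le C_{\omega,x}\big(\Lambda_0(f_n-b)+\Lambda_0(b-b_k)\big).
\]
Letting first $n$ and then $k$ tend to infinity, we see that $\psi$ solves
$\mathrm{Eq}(b,0)$. By uniqueness, the whole sequence converges to $\psi$.

The choice $f_n=b_n$ proves existence and (a). In the situation of (b),
Lemma~\ref{lem:Lambda} gives $\Lambda_0(f_n-b)\to0$ in probability, and we apply the above
argument along almost surely convergent subsequences.
\end{proof}

We deduce strong well-posedness in the usual probabilistic sense.

\begin{corollary}\label{cor:strong}
Under the hypotheses of Theorem~\ref{thm:main}, $u$ is a regularized solution of class
$5/8$ which is adapted to the filtration of the noise. Every regularized solution of class
$5/8$ with the same noise and initial datum coincides with $u$ almost surely. Thus strong
existence, pathwise uniqueness and uniqueness in law hold for \eqref{she} whenever
$\alpha>-3/2$.
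\end{corollary}

\begin{proof}
Write $u=Z+\psi$. By \eqref{M3} and Lemma~\ref{lem:apriori}, there is a constant $N$ such
that
\begin{align*}
|\psi_t(x)-P_{t-s}\psi_s(x)|&\le C(1+\Lambda_x^*)^N(t-s)^{5/8},\\
|M^{f_n}_{0,t}[\psi](x)-\psi_t(x)|&\le C(1+\Lambda_x^*)^N\Lambda_x(f_n-b).
\end{align*}
The first bound gives \eqref{class}. The second one and Lemma~\ref{lem:Lambda} give the
convergence required in Definition~\ref{def:reg}.

Conversely, let $Z+\psi$ be any regularized solution of class $5/8$, and extend $\psi$ by
zero to negative times. From \eqref{class} we get $\|\psi_t(x)\|_{L^m}\le C$ and, comparing
$\psi_t$ with $P_h\psi_{t-h}$,
\[
\|\psi_t(x)-\psi_t(y)\|_{L^m}\le C\big(h^{5/8}+h^{-1/2}|x-y|\big),\qquad0<h\le1 .
\]
The choice $h=\min\{|x-y|,1\}$ gives the bound $C|x-y|^{1/2}$. Using \eqref{class} again,
we obtain $\|\psi_t(x)-\psi_s(x)\|_{L^m}\le C|t-s|^{1/4}$. By Kolmogorov's criterion on unit
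squares, $\psi$ almost surely grows at most linearly. Lemma~\ref{lem:kolm}, applied to
$X(s,t,x)=\psi_t(x)-P_{t-s}\psi_s(x)$ with $\lambda=5/8>\kappa$, now shows that
$\psi\in\cV$ almost surely.

Consequently, $M^{b_n}_{0,t}[\psi]$ converges almost surely and locally uniformly to
$M^b_{0,t}[\psi]$. By Definition~\ref{def:reg} it also converges in probability to
$\psi_t$. Hence $Z+\psi$ is almost surely a pathwise mild solution, and
Theorem~\ref{thm:main} applies. Uniqueness in law follows from part (a) of that theorem.
\end{proof}

\begin{remark}
Mollification preserves the order of distributions. So Theorem~\ref{thm:main}(a) and the
classical comparison principle also show that the solution is almost surely nondecreasing
in $u_0$ and in $b$.
\end{remark}

\section{Examples}\label{sec:ex}

We first list some drifts to which Theorem~\ref{thm:main} applies. Then we show that its
range of exponents cannot be enlarged.

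\begin{example}
Every finite signed measure $b$ on $\R$ belongs to $\cC^{-1}$, since
$\|P_\tau b\|_\infty\le C_b\tau^{-1/2}$. This includes the skew stochastic heat equation of
\cite{BZ}. Pathwise uniqueness in this case is due to \cite{ABLM}.
Theorem~\ref{thm:main} adds uniqueness path by path.
\end{example}

\begin{example}
Let $0<\gamma<1/2$, and let $b$ be a nonzero multiple of the distributional derivative of
$|a|^{-\gamma}$. Then \eqref{she} describes a string in an attracting or repelling singular
potential. By homogeneity, $\|P_\tau b\|_\infty=C_b\tau^{-(1+\gamma)/2}$. Thus $b$ belongs
to $\cC^{-1-\gamma}$ but not to $\cC^{-1}$. Corollary~\ref{cor:strong} gives a unique strong
solution.
\end{example}

\begin{example}\label{ex:lac}
Let $\theta_k(t,x)$ be arbitrary measurable phases and let $\alpha<0$. The series
\[
b(t,x,a)=\sum_{k\ge0}2^{-k\alpha}\sin\big(2^ka+\theta_k(t,x)\big)
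\]
defines a drift of class $\cC^\alpha$, because
$\sum_k2^{-k\alpha}e^{-4^k\tau/2}\le C\tau^{\alpha/2}$. Our results apply for
$\alpha>-3/2$, although $b$ need not have any continuity in $t$ or $x$.
\end{example}

A single travelling wave of the kind appearing in Example~\ref{ex:lac} drags the string
along. At the critical amplitude this effect survives in the limit.

\begin{proposition}\label{prop:sharp}
Let $D=\R$ and $u_0=0$, and let $Z+\psi^n$ be the solution of \eqref{she} with the regular
drift
\[
f_n(t,a)=n^{3/2}\sin(na-n^4t).
\]
Then $f_n\to0$ in $\cC^{\alpha-}$ for every $\alpha\le-3/2$. However, $\psi_t^n(x)$ is
bounded in $L^2(\Omega)$ and $\E\psi^n_t(x)\to c_*t$ for a constant $c_*>0$. In particular,
the solutions do not converge in probability to the solution $Z$ with drift zero, and
Theorem~\ref{thm:main}(b) fails for $\alpha\le-3/2$.
\end{proposition}

\begin{proof}
The first claim follows from $\|f_n\|_\gamma\le Cn^{3/2+\gamma}$. We write $\psi=\psi^n$ and
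put $\delta=n^{-4}(\log n)^3$ and $F_t=f_n(Z_t+\psi_t)$. Let
$\bar F_t=\E[F_t\,|\,\cF_{t-\delta}]$ for $t\ge\delta$, and $\bar F_t=0$ for $t<\delta$.

\emph{Step 1: the conditional drift.} Let $s=t-\delta\ge0$ and $v_r=Z_r+P_{r-s}\psi_s$ for
$r\in[s,t]$. Then $Z_r+\psi_r-v_r=\int_s^rP_{r-r'}F_{r'}\dd r'$, which is bounded by
$n^{3/2}\delta$. Taylor's formula gives
\[
F_t=f_n(v_t)+f_n'(v_t)\int_s^tP_{t-r}f_n(v_r)\dd r+O(n^{13/2}\delta^2),
\]
and the error tends to zero. Given $\cF_s$, the field $v$ is Gaussian with nonnegative
covariances, and $v_t(x)$ has variance $\sqrt{\delta/\pi}$. So the conditional expectations
of $e^{inv_t(x)}$ and of $e^{in(v_t(x)+v_r(y))}$ have modulus at most
$\exp(-c(\log n)^{3/2})$, which decays faster than any power of $n$.

We now use $2\cos a\sin a'=\sin(a'+a)+\sin(a'-a)$ and substitute
$t-r=\tau=n^{-4}\theta$. This gives
\begin{equation}\label{Fbar}
\bar F_t(x)=\frac12\int_0^{(\log n)^3}\!\!\int_\R g_1(\zeta)\,
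\E\big[\sin(\theta+nY)\,\big|\,\cF_s\big]\dd\zeta\dd\theta+o(1),
\end{equation}
where $Y=v_{t-\tau}(x+\sqrt\tau\zeta)-v_t(x)$ and the error is uniform in $(t,x,\omega)$.
The noise on $[t-\tau,t]$ contributes $\sqrt{\tau/\pi}$ to the conditional variance of $Y$.
Hence the conditional expectation in \eqref{Fbar} is bounded by $e^{-c\sqrt\theta}$, and
$|\bar F|\le C$.

\emph{Step 2: bounds for $\psi$.} The random variables $P_{t-r}(F_r-\bar F_r)(x)$ are
bounded by $2n^{3/2}$. For $r\ge\delta$ they are centered, and they are uncorrelated when
the times $r$ differ by at least $\delta$. Therefore
\begin{equation}\label{psibar}
\Big\|\psi_t(x)-\int_0^tP_{t-r}\bar F_r(x)\dd r\Big\|_{L^2}\le Cn^{3/2}\sqrt\delta\longrightarrow0,
\end{equation}
and $\|\psi_t(x)\|_{L^2}\le C$. Extend $\psi$ and $F$ by zero to negative times, and
differentiate $\psi_s=P_h\psi_{s-h}+\int_{s-h}^sP_{s-r}F_r\dd r$ with $h=n^{-3/2}$. We obtain
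\[
\|\partial\psi_s(x)\|_{L^2}\le C\big(h^{-1/2}+n^{3/2}h^{1/2}\big)\le Cn^{3/4}.
\]

\emph{Step 3: the limit.} Fix $t>0$, $x$, $\theta$ and $\zeta$. By Step 2, the contribution
of $\psi_s$ to $nY$ has $L^2$-norm at most
$Cn^{7/4}\sqrt\tau\br\zeta=Cn^{-1/4}\sqrt\theta\br\zeta$, which tends to zero. The remaining
part $n(Z_{t-\tau}(x+\sqrt\tau\zeta)-Z_t(x))$ is a centered Gaussian variable. By scaling,
its variance converges to $\sqrt\theta\,V(\zeta)$, where
\[
V(\zeta)=\int_0^1\|g_r\|_{L^2(\R)}^2\dd r
+\int_0^\infty\|g_{r+1}-g_r(\cdot-\zeta)\|_{L^2(\R)}^2\dd r\ \in[\pi^{-1/2},\infty).
\]
Dominated convergence in \eqref{Fbar} now yields
\[
\E\bar F_t(x)\longrightarrow c_*:=\frac12\int_0^\infty k(\theta)\sin\theta\dd\theta,\qquad
k(\theta)=\int_\R g_1(\zeta)\,e^{-\sqrt\theta\,V(\zeta)/2}\dd\zeta .
\]
The function $k$ is integrable and strictly decreasing, so $c_*>0$. By \eqref{psibar} and
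bounded convergence, $\E\psi_t^n(x)\to c_*t$. Since $\psi_t^n(x)$ is bounded in
$L^2(\Omega)$, it cannot tend to zero in probability for $t>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABGS} L.~Anzeletti, O.~Butkovsky, M.~Gerencs\'er, A.~Shaposhnikov.
Uniqueness for stochastic differential equations in Hilbert spaces with irregular drift.
arXiv:2512.25003, version of February 2026.

\bibitem{ABLM} S.~Athreya, O.~Butkovsky, K.~L\^e, L.~Mytnik.
Well-posedness of stochastic heat equation with distributional drift and skew stochastic
heat equation. \emph{Comm. Pure Appl. Math.} 77 (2024).

\bibitem{BZ} S.~K.~Bounebache, L.~Zambotti.
A skew stochastic heat equation. \emph{J. Theoret. Probab.} 27 (2014).

\bibitem{BM19} O.~Butkovsky, L.~Mytnik.
Regularization by noise and flows of solutions for a stochastic heat equation.
\emph{Ann. Probab.} 47 (2019).

\bibitem{BM24} O.~Butkovsky, L.~Mytnik.
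Weak uniqueness for singular stochastic equations. arXiv:2405.13780.

\bibitem{CG} R.~Catellier, M.~Gubinelli.
Averaging along irregular curves and regularisation of ODEs.
\emph{Stochastic Process. Appl.} 126 (2016).

\bibitem{CIL} M.~G.~Crandall, H.~Ishii, P.-L.~Lions.
User's guide to viscosity solutions of second order partial differential equations.
\emph{Bull. Amer. Math. Soc.} 27 (1992).

\bibitem{Davie} A.~M.~Davie.
Uniqueness of solutions of stochastic differential equations.
\emph{Int. Math. Res. Not.} (2007).

\bibitem{Gub} M.~Gubinelli.
Controlling rough paths. \emph{J. Funct. Anal.} 216 (2004).

\bibitem{GP} I.~Gy\"ongy, \'E.~Pardoux.
On quasi-linear stochastic partial differential equations.
\emph{Probab. Theory Related Fields} 94 (1993).

\bibitem{Hairer} M.~Hairer.
A theory of regularity structures. \emph{Invent. Math.} 198 (2014).

\bibitem{HR} E.~Hess-Childs, K.~Rowan.
Sharp pathwise nonuniqueness for additive SDEs. arXiv:2604.23883.

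\bibitem{KNS} C.~Kuehn, A.~Neam\c{t}u, S.~Sonner.
Random attractors via pathwise mild solutions for stochastic parabolic evolution equations.
\emph{J. Evol. Equ.} 21 (2021).

\bibitem{Le} K.~L\^e.
A stochastic sewing lemma and applications. \emph{Electron. J. Probab.} 25 (2020).

\bibitem{OW} F.~Otto, H.~Weber.
Quasilinear SPDEs via rough paths. \emph{Arch. Ration. Mech. Anal.} 232 (2019).

\bibitem{PV} M.~Pronk, M.~Veraar.
A new approach to stochastic evolution equations with adapted drift.
\emph{J. Differential Equations} 256 (2014).

\end{thebibliography}

\end{document}
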